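\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\A{\mathcal A}
\newcommand\F{\mathcal F}
\newcommand\LL{\mathcal L}
\newcommand\PP{\mathcal P}
\newcommand\K{\mathcal K}
\newcommand\M{\mathcal M}
\newcommand\D{\mathcal D}
\newcommand\G{\mathcal G}
\newcommand\Z{\mathbf Z}
\newcommand\eps{\epsilon}
\newcommand\htop{h_{\mathrm{top}}}
\newcommand\hcov{h_{\mathrm{cov}}}
\newcommand\hper{h_{\mathrm{per}}}
\newcommand\hsc{h_{\mathcal{SC}}}
\newcommand\new[1]{\textbf{#1}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{defi}{Definition}

\title{Subshifts with Sparse Forbidden Words}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
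We study subshifts whose forbidden words grow at an exponential rate smaller
than the topological entropy. They include Buzzi's subshifts of quasi-finite
type and all power-free shifts of positive entropy. We prove that they have
finitely many ergodic measures of maximal entropy, each Bernoulli and
exponentially mixing up to a period. This settles a question of Buzzi. We also
obtain asymptotics for words and circular words, and we continue the growth
series meromorphically to an optimal disk, determined by the harmonic mean of
the two growth rates.
\end{abstract}

\section{Introduction}

In 1906 Axel Thue \cite{Thue} wrote down an infinite word on three letters
containing no square $uu$. The square-free sequences form a subshift with
positive entropy \cite{Brandenburg}, infinitely many forbidden words and no
periodic orbit. When only finitely many words are forbidden, one matrix
describes the measures of maximal entropy, the periodic orbits and the zeta
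function (see \cite{LM}). How many words can be forbidden before this
description breaks down?

Buzzi \cite{QFT} showed that it survives for \new{subshifts of quasi-finite
type} (Q.F.T.). His hypothesis amounts to requiring that the \emph{prefixes},
or the \emph{suffixes}, of the minimal forbidden words grow exponentially more
slowly than the language. In a footnote he asked for a subshift with infinitely
many maximum measures\footnote{That is, ergodic invariant probability measures
of maximal entropy.} in which the minimal forbidden words themselves grow
exponentially more slowly than the language.

We show that there is no such subshift. An entropy gap for any defining list of
forbidden words already gives:
\begin{itemize}
\item finitely many maximum measures, each Bernoulli up to a period;
\item exact asymptotics and equidistribution for circular words;
\item meromorphic extension of the associated generating functions.
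\end{itemize}
These subshifts may have no periodic point, so no Markov diagram with cycles
embeds in them. We use instead a graph whose edges carry signs.

\subsection{Definitions}

Write $\gr(a_n):=\limsup_n\frac1n\log^+a_n$. A \new{list} is a set $\F$ of
nonempty words over a finite alphabet $\A$, none of which is a factor of
another. Any set of forbidden words can be pruned to a list. Let
$\Sigma\subset\A^\Z$ be the subshift avoiding $\F$, assumed nonempty, and let
$\sigma$ be the shift. Put
\[
 \F_n:=\F\cap\A^n,\qquad f:=\gr(\#\F_n),\qquad h:=\htop(\Sigma).
\]
Every subshift is defined by the list $\M(\Sigma)$ of its minimal forbidden
words. For that list, $f$ is the entropy $h_\M(\Sigma)$ of \cite{Beal}.

\begin{defi}
The list $\F$ is \new{sparse} if $f<h$.
\end{defi}

Let $\LL_n$ be the set of words of length $n$ avoiding $\F$. Let $\Sigma_n$ be
the subshift of finite type avoiding the words of $\F$ of length at most $n$.
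The admissible \new{circular words} of length $n$ are the elements of
\[
 \PP_n:=\{x\in\Sigma_n:\sigma^nx=x\}\subset\A^{\Z/n\Z}.
\]
The $n$-periodic points of $\Sigma$ form the subset $\PP_n\cap\Sigma$. Set
\begin{gather*}
 L(z):=\sum_{n\ge0}\#\LL_n\,z^n,\\
 \zeta_\F(z):=\exp\sum_{n\ge1}\frac{z^n}n\#\PP_n,\qquad
 \zeta_\Sigma(z):=\exp\sum_{n\ge1}\frac{z^n}n\#(\PP_n\cap\Sigma).
\end{gather*}
The last of these is the Artin--Mazur zeta function.

\begin{defi}
Let $\K_N(n)$ be the set of $x\in\A^{\Z/n\Z}$ in which every position belongs
to an arc, of length in $(N,n]$, spelling a word of $\F$. The \new{covering
entropy} and the \new{periodic defect} of $\F$ are
\[
 \hcov:=\inf_N\gr(\#\K_N(n)),\qquad \hper:=\gr(\#(\PP_n\setminus\Sigma)).
\]
\end{defi}

\subsection{Examples and related classes}

We recall the notions of \cite{QFT}. A word $au$ of $\Sigma$, with $a\in\A$ and
$u$ nonempty, is a \emph{left constraint} if for some $v$ the word $uv$ appears
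in $\Sigma$ and $auv$ does not. Take the growth rates of the left constraints
of $\Sigma$ and of its mirror image, and call the smaller one $\hsc(\Sigma)$.
Then $\Sigma$ is a Q.F.T.\ if $\hsc(\Sigma)<h$. It is a \emph{weak-Q.F.T.} if
this holds when one counts only the \emph{extendable} constraints, namely the
suffixes of left-infinite words having infinitely many left constraints as
suffixes.

\begin{lem}\label{lem-qft}
For $\F=\M(\Sigma)$ we have $\max(f,\hcov,\hper)\le\hsc(\Sigma)$. In
particular, every Q.F.T.\ is defined by a sparse list.
\end{lem}

The difference can be the whole entropy:

\begin{lem}\label{lem-strict}
There is a subshift with $h>0$ which is not even a weak-Q.F.T., and for which
$\M(\Sigma)$ satisfies $f=\hcov=\hper=0$.
\end{lem}

The exponent of a word is its length divided by its least period. For
$\beta>1$, a \new{$\beta$-free shift} is defined by the list of minimal words
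of exponent $\ge\beta$, or by the list of minimal words of exponent $>\beta$.

\begin{lem}\label{lem-power}
These lists satisfy $f\le h/\beta$. They are sparse whenever $h>0$.
\end{lem}

The closest results after \cite{QFT} assume that the list is small in an
explicit sense. Pavlov \cite{Pavlov} proved that there is a unique maximum
measure, with the K-property, when
\begin{equation}\label{eq-pavlov}
 \sum_n n^2\,\#\F_n\,(3/\#\A)^{n/3}<1/36.
\end{equation}
Climenhaga \cite{Climenhaga} proved uniqueness for $\beta$-free shifts with
$\beta>12$, and asked whether the measure is Bernoulli. Bui and Rosenfeld
\cite{BR} proved $\#\LL_n=O(e^{nh})$ under a smallness condition recalled in
Section \ref{sec-proofs}. They also showed that circular and ordinary
square-free words have the same growth rate over five or more letters. Shur
\cite{Shur} had raised this question for three letters.

Gurevich \cite{Gurevich} gave a uniqueness criterion in terms of the speed of
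convergence of $\htop(\Sigma_n)$. This speed will also play a part in our proof.

\subsection{Basic properties}

\begin{lem}\label{lem-growth}
For every list, $\#\LL_n\ge e^{nh}$ and $\gr(\#\LL_n)=h$. Hence $f\le h$.
\end{lem}

\begin{prop}\label{prop-cov}
If $h>0$, then
\[
 f\le\hcov\le\frac{2fh}{f+h}.
\]
Thus $\F$ is sparse if and only if $\hcov<h$. Moreover, for every list, $f$,
$\hcov$ and $\hper$ are at most the growth rate of the set of prefixes of words
of $\F$. The same holds for suffixes.
\end{prop}

\section{Main results}

Call a probability measure on $\A^\Z$ \new{exponentially weak Bernoulli} if the
joint law of $(x_i)_{i<0}$ and $(x_i)_{i\ge g}$ is within $O(\kappa^g)$, in
total variation, of the product of their laws, for some $\kappa<1$. Such a
measure, if $\sigma^p$-invariant, is Bernoulli for $\sigma^p$ by the theorem of
Friedman and Ornstein \cite{FO}.

\begin{theo}\label{theo-main}
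Let $\Sigma$ be defined by a sparse list $\F$; for instance, let
$h_\M(\Sigma)<\htop(\Sigma)$ and $\F=\M(\Sigma)$. Then the following hold, for
some $\kappa<1$.
\begin{enumerate}
\item $\Sigma$ has finitely many maximum measures $\mu_1,\dots,\mu_r$. Each
$\mu_i$ is Bernoulli up to a period $p_i$. More precisely, it is the average of
$p_i$ mutually singular, exponentially weak Bernoulli measures, which $\sigma$
permutes cyclically.
\item $L$ extends meromorphically, and $1/\zeta_\F$ holomorphically, to the
disk $|z|<e^{-\hcov}$. This disk contains
\[
 |z|<\exp\Bigl(-\frac{2fh}{f+h}\Bigr).
\]
The function $1/\zeta_\Sigma$ extends holomorphically to
$|z|<e^{-\max(\hcov,\hper)}$.
\item For every locally constant function $\varphi$ on $\A^\Z$,
\[
 e^{-nh}\sum_{x\in\PP_n}\varphi(x)=\sum_{i:\,p_i\mid n}p_i\,\mu_i(\varphi)
 +O(\kappa^n).
\]
If $\hper<h$, the same formula holds for the $n$-periodic points of $\Sigma$.
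\item On each residue class of $n$ modulo $\operatorname{lcm}(p_1,\dots,p_r)$,
we have $e^{-nh}\#\LL_n=q(n)+O(\kappa^n)$ for a nonzero polynomial $q$ of
degree less than $r$.
\item $\htop(\Sigma_n)-h=O(\kappa^n)$.
\end{enumerate}
\end{theo}

By Lemma \ref{lem-qft}, this contains the three conclusions of the main theorem
of \cite{QFT} for a Q.F.T., with a disk at least as large. It also contains,
for these subshifts, the later results of \cite{Puzzles} on the leading poles
and on equidistribution. In the example of Lemma \ref{lem-strict}, to which
\cite{QFT} does not apply, $\zeta_\Sigma$ is meromorphic on the whole unit
disk. We add nothing on general weak-Q.F.T., which can have infinitely many
maximum measures.

The next statement shows that the entropy gap cannot be weakened by much, that
the harmonic mean is optimal, and that a condition on $\hper$ is needed.

\begin{prop}\label{prop-sharp}
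\leavevmode
\begin{enumerate}
\item There is a list with $h>0$ and $\#\F_n\le e^{nh-n/\log n}$ for all large
$n$, whose subshift has uncountably many maximum measures. None of them is
Bernoulli up to a period.
\item For each $t\in(0,1)$ there is a subshift for which $\M(\Sigma)$ satisfies
$f=th>0$ and $\hper\le2fh/(f+h)$, and for which the circle
$|z|=e^{-2fh/(f+h)}$ is the natural boundary of both $L$ and $\zeta_\Sigma$.
\item There is a subshift with $h_\M(\Sigma)=0<h$ for which $|z|=e^{-h}$ is the
natural boundary of $\zeta_\Sigma$.
\end{enumerate}
\end{prop}

\begin{coro}\label{coro-power}
Every $\beta$-free shift of positive entropy has finitely many maximum
measures, each Bernoulli up to a period. Its series $L$ is meromorphic on
$|z|<e^{-2h/(\beta+1)}$, and $\limsup_n e^{-nh}\#\PP_n$ is a positive integer.
\end{coro}

In particular $\gr(\#\PP_n)=h$ for ternary square-free words, which answers
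Shur's question. The next corollary answers Climenhaga's question, and improves
Pavlov's K-property to Bernoulli.

\begin{coro}\label{coro-unique}
Let $\#\A\ge2$ and $b=\frac34\#\A$. If $\sum_{w\in\F}|w|b^{-|w|}<1/3$, then the
maximum measure is unique and exponentially weak Bernoulli, and
$\#\LL_n=Ce^{nh}(1+O(\kappa^n))$ with $C>0$, $\kappa<1$. This applies under
\eqref{eq-pavlov}, and to all $\beta$-free shifts with $\beta\ge12$.
\end{coro}

Theorem \ref{theo-main} rests on a structure theorem. In a graph whose edges
carry a letter and a sign in $\{-1,0,1\}$, the label of a path is the word it
spells, and its sign is the product of the signs of its edges. Closed paths
have a marked starting vertex.

\begin{theo}\label{theo-struc}
Let $\F$ be a list and $\rho>e^{\hcov}$. There are a countable oriented graph
$\G$ of this kind, a finite set $Q$ of vertices meeting every closed path, and
a vertex $q_0\in Q$, such that:
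\begin{enumerate}
\item the signs of the paths from $q_0$ to $Q$ with label $w$ add up to $1$ if
$w$ avoids $\F$, and to $0$ otherwise;
\item the signs of the closed paths of length $n$ with label
$x\in\A^{\Z/n\Z}$ add up to $1_{\PP_n}(x)+e(x)$, where
$\sum_x|e(x)|=O(\rho^n)$;
\item on a weighted $\ell^\infty$ space, the signed adjacency matrix $T$ is the
sum of a bounded operator of finite rank and an operator of norm at most $\rho$.
\end{enumerate}
\end{theo}

The signs come from the cluster method of Goulden and Jackson \cite{GJ}; see
\cite{EZ} for circular words and \cite{Zhuang} for words read along a graph. We
apply that method only to the long forbidden words. Separating a finite part of
a diagram from a remainder of small growth is the strategy of Hofbauer and
Keller \cite{HK} and of \cite{QFT}.

\subsection*{Some questions}

\begin{itemize}
\item Is $r=p_1=1$ for the ternary square-free shift? We do not prove this. By
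Theorem \ref{theo-main}, it would imply the conjecture $\#\LL_n\sim Ce^{nh}$ of
Noonan and Zeilberger \cite{NZ}. Uniqueness for all power-free shifts of
positive entropy is asked in \cite{Climenhaga}.
\item Does Theorem \ref{theo-main} extend to H\"older potentials, under a
pressure gap for the forbidden words?
\end{itemize}

\subsection*{Outline of the paper}

Section \ref{sec-examples} contains the examples and Section \ref{sec-basic}
the bounds on $\hcov$. The graph is built in Section \ref{sec-diagram} and its
spectrum is studied in Section \ref{sec-spectrum}. Section \ref{sec-phases}
matches the leading eigenvalues with the maximum measures. Section
\ref{sec-proofs} concludes. The proof of Theorem \ref{theo-main} makes no use
of Section \ref{sec-examples}.

\section{Construction of the examples and comparisons}\label{sec-examples}

Suppose that no word of a list $\F$ begins or ends with the letter $0$. Then
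$0^\infty w0^\infty\in\Sigma$ for every $w$ avoiding $\F$, so that
$\F=\M(\Sigma)$. This applies to Lemma \ref{lem-strict} and to the last two
parts of Proposition \ref{prop-sharp}.

\begin{proof}[Proof of Lemma \ref{lem-qft}]
If $auv\in\M(\Sigma)$ with $u,v$ nonempty, then $au$ is a left constraint. So
the prefixes of words of $\M(\Sigma)$ grow no faster than the left constraints.
Apply Proposition \ref{prop-cov}, and argue symmetrically for suffixes.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-strict}]
Enumerate the words $u_1,u_2,\dots$ over $\{0,1,2\}$ whose first and last
letters are nonzero. If $u_k$ avoids the words forbidden so far, forbid
$u_k0^{n_k}u_k$, where $n_k$ is even and exceeds both $2|u_k|$ and the lengths
of the earlier forbidden words. This gives a list with at most one word of each
length, and $\{1,2\}^\Z\subset\Sigma$. Hence $h>0$ and $f=\hcov=0$.

Every period of $u_k0^{n_k}u_k$ exceeds $n_k$, hence half its length. So each
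$x\in\PP_n\setminus\Sigma$ contains a forbidden word of length in $(n,2n)$,
which determines $x$ up to a shift. There are at most $n^2$ such $x$, and
$\hper=0$.

The allowed words with nonzero ends have growth rate $h$. Each such word $u$,
of length at least $2$, is a proper prefix of a minimal forbidden word, hence a
left constraint. If $j>|u|$ is odd, then $10^ju$ is again allowed, because the
longest run of zeros in a forbidden word has even length. Iterating shows that
$u$ is extendable. The same holds in the mirror image.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-power}]
A word of $\F_n$ is determined by a proper prefix of length at most $n/\beta$,
and this prefix avoids $\F$. Apply Lemma \ref{lem-growth}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-sharp}, part 1]
We alternate blocks of low and high entropy, and impose each new rule through
words made of two low blocks and one high block. Put $\ell_0=1$, $g_0=2^8$,
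$y_0=2g_0$, $M_k=2^{g_k/16-1}$ and
\[
 \ell_{k+1}=M_k\ell_k,\qquad g_{k+1}=M_kg_k/8,\qquad
 y_{k+1}=\tfrac{M_k}2\bigl(2y_k-\tfrac{17}{16}g_k\bigr).
\]
By induction, with $\eta=\frac{39}{28}g_0$,
\[
 g_k=g_08^{-k}\ell_k,\qquad y_k=\eta\ell_k+\tfrac{17}{28}g_k\ge2g_k.
\]

For $\tau\in\{0,1\}^k$ we define sets $A_\tau$, $B_\tau$ of words of length
$\ell_k$, of cardinalities $2^{y_k-g_k}$ and $2^{y_k}$. For $k=0$ they are
disjoint sets of letters, which make up $\A$. Given $\tau$, split $A_\tau$ into
$2M_k$ equal parts $A^{e,i}$, with $e\in\{0,1\}$ and $0\le i<M_k$. For
$i<M_k/2$ let $B^i\subset B_\tau$ have relative size $2^{-g_k/4}$. For the
other $i$ let $B^i=B_\tau$. Concatenating in increasing order of $i$, set
\[
 A_{\tau e}:=\prod_{i<M_k/2}A^{e,i}B^i,\qquad
 B_{\tau e}:=\prod_{i\ge M_k/2}A^{e,i}B^i .
\]
These sets have the required cardinalities.

Let $X_\tau$ be the subshift of alternating concatenations of words of $A_\tau$
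and $B_\tau$. Suppose that a word of $A_\tau$ occurs in a point of $X_{\tau'}$,
with $|\tau'|=|\tau|$. Then $\tau'=\tau$ and the occurrence is one of the
$A$-blocks of that point. This follows by induction, since a word of
$A_{\tau e}$ begins with a word of $A^{e,0}$. Hence the $X_\tau$ with
$|\tau|=k$ are disjoint, and each factors onto the rotation of
$\Z/2\ell_k\Z$. Also, one passes from $\bigcup_{|\tau|=k}X_\tau$ to
$\bigcup_{|\tau|=k+1}X_\tau$ by forbidding, for each $\tau$, the words of
$A_\tau B_\tau A_\tau$ that lie in no $A^{e,i}B^iA^{e,i+1}$, with $i+1$ read
modulo $M_k$.

The entropy of a decreasing intersection of subshifts is the limit of their
entropies. So $\Sigma:=\bigcap_k\bigcup_{|\tau|=k}X_\tau$ has entropy
$h=\eta\log2$, and so does each of the uncountably many disjoint subshifts
$\bigcap_kX_{\tau_1\dots\tau_k}$. Each of these carries a maximum measure. Every
ergodic measure has cyclic factors of unbounded order, so none is Bernoulli up
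to a period.

Apart from those of length $2$, the forbidden words have lengths $n=3\ell_k$,
and
\[
 \#\F_n\le2^{k+3y_k-2g_k}=e^{nh}\,2^{k-5g_k/28}.
\]
Since $g_k\ge2^{12k+8}$ and $n\ge M_{k-1}$, we have $8^k=o(\log n)$. Hence
$k+n/\log n=o(g_k)$, which gives the bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-sharp}, part 2]
Let $s=2t/(1+t)$ and $\A=\{0,a,b\}$. Put $\ell_k=\lfloor s4^k\rfloor+2^k$ and
$j_k=4^k-\ell_k$. We use only indices $k\ge k_0$, with $k_0$ so large that
$j_k\ge3$ is increasing. Let $u_k=a0^{j_k-2}b$. Inductively, let $V_k$ be the
set of words of length $\ell_k$ that contain neither $0^{j_k-2}$ nor a word of
$u_iV_iu_i$ with $i<k$. Put $v_k=\#V_k$ and $\F=\bigcup_ku_kV_ku_k$.

A word that begins with $a$, ends with $b$ and meets an occurrence of $u_k$
must contain that occurrence. Comparing the longest runs of zeros, we see that
$\F$ is a list. We also see that two distinct occurrences of forbidden words
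can overlap only if they have the same index $k$, and that the overlap is then
exactly $u_k$.

We have $h>0$, as $\{a,b\}^\Z\subset\Sigma$. The set $V_k$ consists of the
words of $\LL_{\ell_k}$ not containing $0^{j_k-2}$. Since $j_k/\ell_k$ has a
positive limit, Lemma \ref{lem-growth} shows that only $o(e^{h\ell_k})$ words
are left out. So, for large $k$,
\begin{equation}\label{eq-vk}
 \tfrac12e^{h\ell_k}\le v_k\le\#\LL_{\ell_k}.
\end{equation}
Thus $f=sh/(2-s)=th$ and $2fh/(f+h)=sh$. Put $R=e^{-sh}$. A point of
$\PP_n\setminus\Sigma$ contains a forbidden word overlapping its own translate
by $n$. So $n=4^k$ for some $k$, and there are at most $nv_k$ such points.
Hence $\hper\le sh$.

Now apply inclusion--exclusion to the sets of occurrences of forbidden words.
A chain of $i$ overlapping occurrences spells a word of $u_k(V_ku_k)^i$ and has
sign $(-1)^i$. With $y_k=v_kz^{4^k}$, this gives
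\[
 \frac1{L(z)}=D(z):=1-3z+\sum_k\frac{z^{j_k}y_k}{1+y_k}.
\]
For $n$-periodic sequences, use $n$-periodic sets of occurrences. Those that
split into finite chains contribute $-\log D$ to $\log\zeta_\Sigma$. Those that
form one infinite chain of index $k$ require $n=i4^k$ for some $i$, and their
signed number is $4^k(-v_k)^i$. They contribute $-\log(1+y_k)$. Therefore
\[
 1/\zeta_\Sigma=D\prod_k(1+y_k).
\]

The series $\sum|y_k|$ converges locally uniformly on $|z|<R$, so $L$ is
meromorphic there. As $R>e^{-h}$, it follows that $e^{-nh}\#\LL_n$ grows at
most polynomially. By \eqref{eq-vk}, the roots of $1+y_k$ are then equally
spaced on a circle of radius $R_k$ with
\[
 \log(R/R_k)=h2^{-k}+O(k4^{-k}).
\]
They accumulate from inside at every point of $|z|=R$.

Let $z$ be such a root, with $k$ large. It is a pole of $D$, so $L(z)=0$.
Moreover $\log|y_i(z)|=4^i\log(R_k/R_i)$, which is at most $O(2^i)$ for $i<k$
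and at most $-2^ih/3$ for $i>k$. Hence
\[
 |1/\zeta_\Sigma(z)|=|z|^{j_k}\prod_{i\ne k}|1+y_i(z)|
 \le R^{j_k}e^{O(2^k)}\longrightarrow0 .
\]
A meromorphic continuation of $L$ or $1/\zeta_\Sigma$ across an arc of $|z|=R$
would thus vanish on that arc, which is impossible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-sharp}, part 3]
We remove periodic orbits by forbidding long words, a device also used in
\cite{CCKP}. Enumerate the periodic orbits of $\{0,1,2\}^\Z$ whose least period
$q$ is not a factorial. If the current orbit avoids the words forbidden so far,
forbid one of its factors, chosen with nonzero ends, of length at least $2q$
and longer than all the earlier ones. Then $h_\M(\Sigma)=0$. Every forbidden
word contains a square, so $h>0$ by \cite{Brandenburg}.

Let $n$ be a factorial, and let $x\in\PP_n\setminus\Sigma$ have least period
$n$. A forbidden word of length at least $2n$ in $x$ would have length at least
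$n+q$. By the Fine--Wilf theorem it would have period $\gcd(n,q)$, forcing
$n=q$. So $x$ contains a forbidden word of length in $(n,2n)$, and there are at
most $n^2$ such $x$.

Fix $\theta\in(e^{h/2},e^h)$. Only $O(\theta^n)$ points of $\PP_n$ have least
period smaller than $n$. Hence $\#(\PP_n\cap\Sigma)$ is $\#\PP_n+O(\theta^n)$
if $n$ is a factorial, and $O(\theta^n)$ otherwise. By Theorem
\ref{theo-main}, $\#\PP_n\sim e^{nh}\sum p_i$ along the factorials. Hadamard's
gap theorem now shows that $|z|=e^{-h}$ is the natural boundary of
$\zeta_\Sigma'/\zeta_\Sigma$, hence of $\zeta_\Sigma$.
\end{proof}

\section{Proofs of the basic properties}\label{sec-basic}

\begin{proof}[Proof of Lemma \ref{lem-growth}]
Let $c_k$ be the number of words of length $k$ appearing in $\Sigma$. Then
$\#\LL_k\ge c_k\ge e^{kh}$ by submultiplicativity. Given $k$, compactness
provides $j$ such that the central $k$ letters of any word of $\LL_{k+2j}$
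appear in $\Sigma$. So $\#\LL_n=O(c_k^{n/k})$ for every $k$. Finally,
$\#\F_n\le\#\A\cdot\#\LL_{n-1}$.
\end{proof}

We use Shearer's inequality \cite{Shearer}: if $\mathcal X\subset\A^n$ and
every coordinate lies in at least two of the sets $J_1,J_2,\dots$, then
$(\#\mathcal X)^2$ is at most the product of the cardinalities of the
projections of $\mathcal X$ to the $J_i$.

\begin{proof}[Proof of Proposition \ref{prop-cov}]
For $n>N$ we have $\F_n\subset\K_N(n)$, so $f\le\hcov$.

Fix $\eps>0$. By Lemma \ref{lem-growth} there is $C\ge1$ such that, for all
$k$, $\#\F_k\le Ce^{k(f+\eps)}$ and the words of $\F$ have at most
$Ce^{k(h+\eps)}$ distinct factors of length $k$.

For each $x\in\K_N(n)$ choose a minimal cover of the circle by arcs
$I_1,\dots,I_k$ as in the definition. Among three arcs through one position,
one lies in the union of the other two. So each position is covered at most
twice. Hence $\sum|I_i|=sn$ with $1\le s\le2$, and $k\le2n/N$. The arcs have
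distinct starting points, so there are at most $\binom nk\binom{2n}k$ possible
covers with $k$ arcs. Now
\[
 \lim_{N\to\infty}\ \gr\Bigl(\sum_{k\le2n/N}\binom nk\binom{2n}kC^k\Bigr)=0 .
\]
It therefore suffices to bound, up to a factor $C^k$, the size of the set
$\mathcal X$ of those $x$ with a given cover.

Choosing the forbidden words gives $\#\mathcal X\le C^ke^{sn(f+\eps)}$. For a
second bound, let $J_i$ be the set of positions covered by $I_i$ alone. No
other arc is contained in $I_i$, so $J_i$ is an interval of $I_i$. We have
$\sum|J_i|=(2-s)n$, and the $I_i$ and $J_i$ together cover each position
exactly twice. Shearer's inequality gives
\[
 \#\mathcal X\le C^k\exp\Bigl(\frac n2\bigl(s(f+\eps)+(2-s)(h+\eps)\bigr)\Bigr).
\]
The function $sf$ is nondecreasing in $s$, and $h-s(h-f)/2$ is nonincreasing.
Both equal $2fh/(f+h)$ at $s=2h/(f+h)$. So their minimum never exceeds this
value, and the upper bound on $\hcov$ follows.

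For the last assertion, cut the circle at the starting points of the $I_i$. By
minimality, each of the $k$ pieces is a prefix of the corresponding forbidden
word. The same count then bounds $\hcov$ by the growth rate of the prefixes. A
point of $\PP_n\setminus\Sigma$ contains a forbidden word longer than $n$, and
is determined up to a shift by the first $n$ letters of that word. This bounds
$\hper$. Suffixes are treated symmetrically.
\end{proof}

\section{The signed diagram}\label{sec-diagram}

In this section we prove Theorem \ref{theo-struc}. Choose $\rho_0$ with
$e^{\hcov}<\rho_0<\rho$, and then $N\ge1$ with $\#\K_N(n)=O(\rho_0^n)$.

\subsection*{Clusters}

A \new{bond} is the gap between two consecutive letters. A word of length $n$
has $n-1$ bonds, and a circular word has $n$. A \new{long occurrence} is an
interval, or an arc, of length $k\in(N,n]$ spelling a word of $\F$. It covers
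its $k-1$ inner bonds. For a nonempty word $c$, put
\[
 \sgn(c):=\sum_{\mathcal S}(-1)^{\#\mathcal S},
\]
where $\mathcal S$ ranges over the sets of long occurrences covering all the
bonds. Define $\sgn^\circ(x)$ in the same way for a circular word $x$.

Call $c$ a \new{cluster} if there is at least one such set $\mathcal S$. Letters
are clusters of sign $1$. Clusters of length $n\ge2$ belong to $\K_N(n)$, and
so do circular words with $\sgn^\circ(x)\ne0$.

The first bound in the next lemma is known; see \cite{Gessel} and the
references there to Greene and to Dotsenko and Khoroshkin.

\begin{lem}\label{lem-sign}
We have $|\sgn(c)|\le1$, and $|\sgn^\circ(x)|\le n^2$ for $x\in\A^{\Z/n\Z}$.
\end{lem}

\begin{proof}
Consider a finite family of intervals in a finite totally ordered set $B$,
allowing empty and repeated members. We claim that the signed number of
subfamilies covering $B$ is $0$ or $\pm1$. This is clear if $B$ is empty, or if
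no member contains $\min B$. If exactly one member contains $\min B$, it must
be used. Remove it from the family, and remove its points from $B$ and from the
other members. If two members contain $\min B$, they are nested, say
$I\subset J$. The covers using $J$ cancel in pairs, by adding or removing $I$,
so $J$ can be discarded. The claim follows by induction, and gives the first
bound.

On the circle, fix a bond $b$. As $\F$ is a list, there are at most $n$ long
occurrences covering $b$. Once lifted to $\Z$ around $b$, they are ordered in
the same way by their left and by their right ends. Group the sets $\mathcal S$
according to their first and last members $I,J$ covering $b$. The other members
are chosen among the occurrences lying strictly between $I$ and $J$ or missing
$b$. They have to cover the interval $B$ of bonds left free by $I$ and $J$, and
their traces on $B$ are intervals. By the claim, each of the at most $n^2$
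groups contributes $0$ or $\pm1$.
\end{proof}

The sum of $(-1)^{\#\mathcal S}$ over \emph{all} sets of long occurrences is
$1$ if there is no long occurrence, and $0$ otherwise. Sort the sets
$\mathcal S$ by the bonds they leave uncovered, and cut at these bonds. For a
word $w$ and a circular word $x$, this gives
\begin{align}
 1[w\text{ has no long occurrence}]&=\sum_{w=c_1\dots c_k}\prod_i\sgn(c_i),
 \label{eq-lin}\\
 1[x\text{ has no long occurrence}]&=\sgn^\circ(x)+\sum\prod_i\sgn(c_i).
 \label{eq-circ}
\end{align}
The first sum is over the factorizations of $w$ into clusters. The second is
over the nonempty sets of bonds that cut $x$ into clusters $c_i$.

\subsection*{The graph}

Let $Q=\bigcup_{k\le N}\LL_k$ and let $q_0$ be the empty word. For $q\in Q$ and
$a\in\A$, let $q\cdot a$ be the suffix of $qa$ of length $\min(N,|q|+1)$,
provided that it belongs to $Q$. Define $q\cdot w$ letter by letter.

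To obtain $\G$, start from the vertex set $Q$. For each $q\in Q$ and each
cluster $c$ such that $q\cdot c$ is defined, add a path from $q$ to $q\cdot c$
with label $c$ and with new inner vertices. Its first edge has sign $\sgn(c)$
and its other edges have sign $1$.

\begin{proof}[Proof of Theorem \ref{theo-struc}]
The state $q_0\cdot w$ is defined exactly when $w$ contains no forbidden word
of length at most $N$. In that case the paths from $q_0$ to $Q$ labelled $w$
correspond to the factorizations of $w$ into clusters. So item 1 follows from
\eqref{eq-lin}.

Every closed path meets $Q$. At each visit, the vertex is the word formed by
the preceding $N$ letters of the periodic label. So closed paths of length $n$
correspond to $n$-periodic points $x\in\Sigma_N$ together with a nonempty set
of bonds cutting $x$ into clusters. For $n\ge N$, \eqref{eq-circ} gives
$e(x)=-1_{\Sigma_N}(x)\sgn^\circ(x)$. Item 2 follows from Lemma \ref{lem-sign}.

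Let $d(v)$ be the length of the shortest path from the vertex $v$ to $Q$. Let
matrices act on the complex column vectors $\xi$ with
\[
 \|\xi\|:=\sup_v\rho^{d(v)}|\xi(v)|<\infty .
\]
A vertex outside $Q$ has a single outgoing edge, along which $d$ drops by one.
So the rows of $T$ outside $Q$ define an operator of norm at most $\rho$. The
rows in $Q$ define an operator of finite rank. Its norm is at most
$\sum_c\rho^{1-|c|}$, summed over the clusters, which is finite as
$\rho_0<\rho$.
\end{proof}

\section{Control of the spectrum}\label{sec-spectrum}

From now on $\F$ is sparse and $\lambda:=e^h$. We take
$e^{\hcov}<\rho<\lambda$, as Proposition \ref{prop-cov} allows.

For $\Psi:\A^n\to\mathbf C$, let $T_\Psi(v,v')$ be the sum, over the paths of
length $n$ from $v$ to $v'$, of the sign times the value of $\Psi$ at the
label. The norm bounds above also hold without signs. So
$\|T_\Psi\|\le\Lambda^n\|\Psi\|_\infty$ for some constant $\Lambda$. We have
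$T_{\Psi\otimes\Psi'}=T_\Psi T_{\Psi'}$ and
\begin{equation}\label{eq-words}
 \sum_{w\in\LL_n}\Psi(w)=(T_\Psi1_Q)(q_0).
\end{equation}
Call $\Psi$ a \new{$k$-product} if it is a product of functions of disjoint
blocks of at most $k$ consecutive letters.

\begin{lem}\label{lem-trace}
For each $k$ there is $C_k$ such that, for every $k$-product $\Psi$ on $\A^n$
and every bounded operator $R$ of finite rank,
\[
 \Bigl|\sum_{x\in\PP_n}\Psi(x_0\dots x_{n-1})-\tr R\Bigr|
 \le C_k\,(n+\rk R)\bigl(\|T_\Psi-R\|+\rho^n\|\Psi\|_\infty\bigr).
\]
\end{lem}

\begin{proof}
Let $T'_\Psi$ be the contribution to $T_\Psi$ of the paths whose first $n$
vertices lie outside $Q$. None of them is closed, and
$\|T'_\Psi\|\le\rho^n\|\Psi\|_\infty$.

Sort the other paths by the time $i<n$ of their first visit to $Q$. For
$|u|=i$, the function $\Psi(uv)$ is a sum of at most $(\#\A)^k$ products
$\Psi'(u)\Psi''(v)$. So $F:=T_\Psi-T'_\Psi$ is a sum of at most $n(\#\A)^k$
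operators $T'_{\Psi'}\,1_Q\,T_{\Psi''}$, where $1_Q$ acts by multiplication.
Each has rank at most $\#Q$, and its trace is the sum of its diagonal entries.
By Theorem \ref{theo-struc},
\[
 \tr F=\sum_{\PP_n}\Psi+O(\rho^n\|\Psi\|_\infty).
\]
It remains to use $|\tr(F-R)|\le\rk(F-R)\,\|F-R\|$.
\end{proof}

By item 3 of Theorem \ref{theo-struc}, the spectrum of $T$ in $|z|>\rho$
consists of isolated eigenvalues of finite multiplicity. Let $\theta>\rho$.
List the eigenvalues $\lambda_j$ of modulus at least $\theta$, with algebraic
multiplicity, and let $P_\theta$ be their spectral projection. Then
$T(1-P_\theta)$ has spectral radius less than $\theta$. Lemma \ref{lem-trace}
with $R=T^nP_\theta$, and \eqref{eq-words}, give
\begin{equation}\label{eq-expansion}
 \#\PP_n=\sum_j\lambda_j^n+O(\theta^n),\qquad
 \#\LL_n=\sum_jq_j(n)\lambda_j^n+O(\theta^n),
\end{equation}
where the $q_j$ are polynomials.

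The spectral radius $\lambda'$ of $T$ equals $\lambda$. Indeed,
$\#\LL_n\ge\lambda^n$ gives $\lambda'\ge\lambda$. Along a sequence on which all
$(\lambda_j/|\lambda_j|)^n$ tend to $1$, we eventually have
$\#\LL_n\ge\#\PP_n\ge\frac12(\lambda')^n$. So $\lambda'\le\lambda$.

Let $P:=P_\lambda$, let $E$ be its range, and put
\[
 m:=\dim E\ge1,\qquad U:=\lambda^{-1}T|_E .
\]
The eigenvalues of $U$ have modulus one, and for some $\kappa<1$,
\begin{equation}\label{eq-gap}
 \|\lambda^{-n}T^n-U^nP\|=O(\kappa^n).
\end{equation}
Below, $\kappa<1$ may be increased finitely many times.

\begin{prop}\label{prop-approx}
$\htop(\Sigma_n)-h=O(\kappa^n)$.
\end{prop}

\begin{proof}
For $n\ge N$, recompute the signs on $\G$ using only the forbidden words of
length at most $n$. Call the resulting matrix $T^{(n)}$. Clusters of length at
most $n$ keep their signs, so $\|T^{(n)}-T\|=O((\rho_0/\rho)^n)$.

By \eqref{eq-words} for the truncated list, the spectrum of $T^{(n)}$ contains
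a point $z$ with $\log|z|\ge\htop(\Sigma_n)$. We may assume $|z|>\lambda$. Since
$\|T^k\|=O(k^{m-1}\lambda^k)$,
\[
 1\le\|(z-T)^{-1}\|\,\|T^{(n)}-T\|\le C(1-\lambda/|z|)^{-m}(\rho_0/\rho)^n .
\]
So $1-\lambda/|z|=O((\rho_0/\rho)^{n/m})$.
\end{proof}

Write $H_k(\nu)$ for the entropy of $x_0\dots x_{k-1}$ under $\nu$, and put
\[
 \delta_\ell:=\sum_{k>\ell}(\htop(\Sigma_k)-h)=O(\kappa^\ell).
\]

\begin{lem}\label{lem-entropy}
If $\nu$ is an invariant probability on $\Sigma_n$ and $1\le\ell\le j\le n$,
then
\[
 H_j(\nu)\le H_\ell(\nu)+(j-\ell)h+\delta_\ell .
\]
\end{lem}

\begin{proof}
For $k\le n$, consider the Markov measure of order $k-1$ that agrees with $\nu$
on words of length $k$. It is carried by $\Sigma_k$ and has entropy
$H_k(\nu)-H_{k-1}(\nu)$. This difference is therefore at most
$\htop(\Sigma_k)$. Sum over $\ell<k\le j$.
\end{proof}

\section{The leading eigenvalues}\label{sec-phases}

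Because of the signs, Perron--Frobenius theory does not apply to $T$. We use
instead the positivity of the counts that $T$ represents.

An \emph{exponential polynomial} will mean a finite sum
$\sum_\omega q_\omega(n)\omega^n$, $n\in\Z$, with $|\omega|=1$ and polynomial
coefficients. If it is bounded for $n\ge0$, the coefficients are constant. If
it tends to $0$ as $n\to+\infty$, it vanishes on all of $\Z$.

\subsection*{The limit of the circular words}

Say that a function on $\A^\Z$ has \emph{range} $k\ge1$ if it depends only on
$x_0\dots x_{k-1}$. Let $\D$ be the algebra of complex functions of finite
range. For $\varphi$ of range $k$, put
\[
 \pi(\varphi):=\lambda^{-k}PT_\varphi U^{-k}\in\operatorname{End}(E).
\]
This does not depend on the choice of $k$. We have $\pi(1)=1$ and
$\pi(\varphi\circ\sigma)=U\pi(\varphi)U^{-1}$. Let $\varphi,\psi$ have range
$k$ and let $g\ge k$. Then
$T_{\varphi\cdot\psi\circ\sigma^g}=T_\varphi T^{g-k}T_\psi$, so \eqref{eq-gap}
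gives, for some constant $C$,
\begin{equation}\label{eq-product}
 \|\pi(\varphi\cdot\psi\circ\sigma^g)-\pi(\varphi)U^g\pi(\psi)U^{-g}\|
 \le C^k\kappa^g\|\varphi\|_\infty\|\psi\|_\infty .
\end{equation}
Lemma \ref{lem-trace}, with $R=T_\varphi T^{n-k}P$, gives
\begin{equation}\label{eq-cyclic}
 \lambda^{-n}\sum_{x\in\PP_n}\varphi(x)=\tr(\pi(\varphi)U^n)+O(\kappa^n).
\end{equation}

Taking $\varphi=1$ shows that $\lambda^{-n}\#\PP_n$ is bounded. So for every
$\varphi\in\D$, the exponential polynomial $\tr(\pi(\varphi)U^n)$ is bounded
and has constant coefficients. Say that $n\to\infty$ \new{resonantly} if
$\omega^n\to1$ for each eigenvalue $\omega$ of $U$. Such sequences exist, and a
fixed multiple of one is again one. By \eqref{eq-cyclic} and shift invariance,
\[
 \lambda^{-n}\sum_{x\in\PP_n}\delta_x\longrightarrow\bar\mu
 \quad\text{weakly, as $n\to\infty$ resonantly}.
\]
The limit $\bar\mu$ is a positive invariant measure of mass $m$, carried by
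$\Sigma$, and $\bar\mu(\varphi)=\tr\pi(\varphi)$ on $\D$.

\begin{prop}\label{prop-phases}
There is a finite partition $(X_s)_{s\in S}$ modulo $\bar\mu$, into sets of
positive measure permuted by $\sigma$, with the following properties. Write
$\sigma X_s=X_{\sigma s}$, $\alpha_s=\bar\mu(X_s)$ and
$\nu_s=\alpha_s^{-1}\bar\mu|_{X_s}$.
\begin{enumerate}
\item There is $C$ such that, for $\varphi,\psi$ of range $k$ and $g\ge k$,
\[
 |\nu_s(\varphi\cdot\psi\circ\sigma^g)-\nu_s(\varphi)\nu_s(\psi\circ\sigma^g)|
 \le C^k\kappa^g\|\varphi\|_\infty\|\psi\|_\infty .
\]
\item Every $\alpha_s$ equals $1$.
\item For $\varphi\in\D$ and $j\ge1$,
$\ \tr(\pi(\varphi)U^j)=\sum_{s:\,\sigma^js=s}\nu_s(\varphi)$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: the partition.} Let $\Pi$ be the orthogonal projection of
$L^2(\bar\mu)$ onto the closed span of the eigenfunctions of $\sigma$. We use
the Koopman--von Neumann decomposition, which does not require ergodicity:
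$\Pi$ is the conditional expectation onto an invariant $\sigma$-algebra, and
\[
 \Delta(g):=\bar\mu(\varphi\cdot\psi\circ\sigma^g)
 -\bar\mu(\Pi\varphi\cdot(\Pi\psi)\circ\sigma^g)
\]
satisfies $\frac1n\sum_{g<n}|\Delta(g)|\to0$.

Let $\varphi,\psi\in\D$. By \eqref{eq-product}, the first term of $\Delta(g)$
is $q(g)+o(1)$, where $q(g)=\tr(\pi(\varphi)U^g\pi(\psi)U^{-g})$. This
exponential polynomial is bounded, hence almost periodic. The second term of
$\Delta(g)$ is almost periodic too. An almost periodic sequence whose modulus
has mean zero vanishes identically. So the second term equals $q(g)$ for all
$g$. Hence $\Delta(g)\to0$, and at $g=0$,
\begin{equation}\label{eq-kronecker}
 \tr(\pi(\varphi)\pi(\psi))=\bar\mu(\Pi\varphi\cdot\Pi\psi).
\end{equation}

Taking $\psi=\bar\varphi$ shows that $\pi(\varphi)=0$ implies $\Pi\varphi=0$.
So $\Pi\D$ has finite dimension. It is invariant under composition with
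$\sigma$, hence with $\sigma^{-1}$. The shifts of $\D$ are dense in
$L^2(\bar\mu)$, so $\Pi\D$ is the whole range of $\Pi$. The invariant
$\sigma$-algebra is therefore generated by a finite partition $(X_s)$, and
there are $\varphi_s\in\D$ with $\Pi\varphi_s=1_{X_s}$.

By density, $\Delta(g)\to0$ for all $\varphi,\psi\in L^2(\bar\mu)$. Replacing
$\varphi$ by $1_{X_s}\varphi$ gives
\begin{equation}\label{eq-mixing}
 \nu_s(\varphi\cdot\psi\circ\sigma^g)-\nu_s(\varphi)\nu_s(\psi\circ\sigma^g)
 \longrightarrow0 .
\end{equation}
Let $p$ be the order of $\sigma$ on $S$. The $\nu_s$ are distinct mixing
measures for $\sigma^p$. By the ergodic theorem, the index $s$ of the atom
containing $x$ is almost surely a function of $(x_i)_{i\ge\ell}$, for any
$\ell$.

\emph{Step 2: the rate of mixing.} For $A\in\operatorname{End}(E)$, put
$\chi_s(A):=\alpha_s^{-1}\tr(\pi(\varphi_s)A)$. By \eqref{eq-kronecker},
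$\chi_s(\pi(\varphi))=\nu_s(\varphi)$. We claim that for all $g\in\Z$,
\begin{equation}\label{eq-character}
 \chi_s(\pi(\varphi)U^g\pi(\psi)U^{-g})=\nu_s(\varphi)\nu_s(\psi\circ\sigma^g).
\end{equation}
Both sides are exponential polynomials, the right side being periodic. Their
difference tends to $0$ by \eqref{eq-product} and \eqref{eq-mixing}, which
proves the claim. Applying $\chi_s$ to \eqref{eq-product} now gives item 1.

\emph{Step 3: the $\alpha_s$ are integers.} Let $\mathfrak A:=\pi(\D)$. Modulo
this subspace, the exponential polynomial $\pi(\varphi)U^g\pi(\psi)U^{-g}$
tends to $0$, so it vanishes at $g=0$. Thus $\mathfrak A$ is an algebra. By
\eqref{eq-character}, the $\chi_s$ are multiplicative on $\mathfrak A$. We also
have $U\mathfrak AU^{-1}=\mathfrak A$, and for $A\in\mathfrak A$,
\[
 \tr A=\sum_s\alpha_s\chi_s(A),\qquad \chi_s(UAU^{-1})=\chi_{\sigma s}(A).
\]
The ideal $\mathfrak R:=\mathfrak A\cap\bigcap_s\ker\chi_s$ is normalized by
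$U$, and $\mathfrak A/\mathfrak R\simeq\mathbf C^S$. All powers of an element
of $\mathfrak R$ have trace zero. So its elements are nilpotent and, the
dimension being finite, $\mathfrak R$ is a nilpotent ideal.

Both $\mathfrak A$ and $U$ preserve the filtration of $E$ by the subspaces
$\mathfrak R^iE$. They act, with unchanged traces and eigenvalues, on
\[
 \bar E:=\bigoplus_{i\ge0}\mathfrak R^iE/\mathfrak R^{i+1}E .
\]
There $\mathfrak A$ acts through $\mathbf C^S$. So $\bar E=\bigoplus_sE_s$,
where $A\in\mathfrak A$ acts on $E_s$ as the scalar $\chi_s(A)$, and
$UE_{\sigma s}=E_s$. Since $\pi(\varphi_s)$ acts as the projection onto $E_s$,
\[
 \alpha_s=\tr\pi(\varphi_s)=\dim E_s .
\]
Thus the $\alpha_s$ are positive integers with sum $m$.

\emph{Step 4: $m\le\#S$.} Let $x$ be uniformly distributed on $\PP_n$, and let
$1\le\ell\le g\le n-\ell$. Put $Y=x_{[0,\ell)}$ and $Z=x_{[g,g+\ell)}$. The
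arcs $[0,g+\ell)$ and $[g,n+\ell)$ cover the circle, and they intersect in the
two windows of $Y$ and $Z$. Write $I$ for mutual information. Submodularity of
entropy and Lemma \ref{lem-entropy} give
\begin{align*}
 \log\#\PP_n&\le H(x_{[0,g+\ell)})+H(x_{[g,n+\ell)})-H(Y,Z)\\
 &\le nh+2\delta_\ell+I(Y;Z).
\end{align*}
Let $n\to\infty$ resonantly. Then $\log m\le2\delta_\ell+I(Y;Z)$, where the law
of $x$ is now $\bar\mu/m$. Next let $g\to\infty$ through multiples of $p$. By
\eqref{eq-mixing}, the law of $(Y,Z)$ tends to a mixture of $\#S$ product laws.
The mutual information of such a mixture is at most $\log\#S$. Letting
$\ell\to\infty$ gives $m\le\#S$. With Step 3, this proves item 2.

\emph{Step 5: the traces.} Each $E_s$ is now a line. If $\sigma^js=s$, then
$U^j$ acts on $E_s$ as a scalar $u_{s,j}$ of modulus one. Hence
\[
 \tr(\pi(\varphi)U^j)=\sum_{s:\,\sigma^js=s}u_{s,j}\,\nu_s(\varphi).
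\]
By \eqref{eq-cyclic}, the left side is the limit of
$\lambda^{-n-j}\sum_{\PP_{n+j}}\varphi$ as $n\to\infty$ resonantly. So it is
nonnegative for $\varphi\ge0$. By the end of Step 1, the $\nu_s$ remain
mutually singular on the nonnegative coordinates. Therefore $u_{s,j}\ge0$, that
is, $u_{s,j}=1$.
\end{proof}

\subsection*{No maximum measure is missed}

\begin{prop}\label{prop-all}
No maximum measure of $\Sigma$ is singular with respect to $\bar\mu$.
\end{prop}

\begin{proof}
By Newton's identities, homogeneity and compactness, there is $c>0$ such that
\begin{equation}\label{eq-powersum}
 \max_{1\le j\le m}|z_1^j+\dots+z_m^j|^{1/j}\ge c\max_i|z_i|
 \qquad(z\in\mathbf C^m).
\end{equation}
Fix $b>0$ with $ce^{b/2}\ge m+2$. Suppose that a maximum measure $\mu$ is
singular with respect to $\bar\mu$. Then there is an indicator function
$\varphi$, of some range $k$, with
\[
 \mu(\varphi)\ge1/2,\qquad\bar\mu(\varphi)\le e^{-bm}.
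\]

For $t\ge0$ put $V_t:=\lambda^{-k}T_{e^{t\varphi}}$. This operator depends
continuously on $t$ in norm, and $V_0=\lambda^{-k}T^k$. Choose $\eta<1$ larger
than the spectral radius of $V_0(1-P)$. For small $t$, the spectrum of $V_t$
outside the circle $|z|=\eta$ consists of $m$ eigenvalues $z_i(t)$, counted
with multiplicity. Their spectral projection $P^{(t)}$ satisfies
$\|V_t^n(1-P^{(t)})\|\le C\eta^n$, uniformly in $t$.

By \eqref{eq-words} and Jensen's inequality,
\begin{align*}
 \lambda^{kn}(V_t^n1_Q)(q_0)
 &=\sum_{w\in\LL_{kn}}\exp\Bigl(t\sum_{i<n}\varphi(\sigma^{ki}w)\Bigr)\\
 &\ge\exp\bigl(H_{kn}(\mu)+tn\mu(\varphi)\bigr)\ge\lambda^{kn}e^{tn/2}.
\end{align*}
So $\max_i|z_i(t)|\ge e^{t/2}$.

Let $n\to\infty$ resonantly and take $t=b/n$. Apply \eqref{eq-powersum} to the
numbers $z_i(t)^n$. Along a subsequence there is a fixed $j\le m$ with
$|\sum_iz_i(t)^{nj}|\ge m+2$. On the other hand, apply Lemma \ref{lem-trace} to
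the $k$-product $(e^{t\varphi})^{\otimes nj}$, which is bounded by $e^{bm}$,
and to $R=\lambda^{knj}V_t^{nj}P^{(t)}$. This gives
\[
 \sum_iz_i(t)^{nj}=\lambda^{-knj}\sum_{x\in\PP_{knj}}e^{bj\,y(x)}+o(1),
 \qquad y(x):=\frac1{nj}\sum_{i<nj}\varphi(\sigma^{ki}x).
\]
Since $0\le y\le1$, convexity gives $e^{bjy}\le1+e^{bm}y$. By shift invariance,
$y$ and $\varphi$ have the same sum over $\PP_{knj}$. Therefore
\[
 m+2\le m+e^{bm}\bar\mu(\varphi)\le m+1,
\]
a contradiction.
\end{proof}

\section{Proof of the main results}\label{sec-proofs}

\subsection{The maximum measures}

Let $p_1,\dots,p_r$ be the lengths of the cycles of $\sigma$ on $S$. Let
$\mu_i$ be the average of the $\nu_s$ over the $i$th cycle. By Proposition
\ref{prop-phases}, the $\mu_i$ are ergodic and $\bar\mu=\sum p_i\mu_i$.

For the uniform measure on $\PP_n$ and $k\le n$, we have
$H_k/k\ge H_n/n=\frac1n\log\#\PP_n$. In the resonant limit, this shows that
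$\mu:=\bar\mu/m$ has entropy $h$. So every $\mu_i$ is a maximum measure.
Distinct ergodic measures are mutually singular, so Proposition \ref{prop-all}
shows that there is no other.

It remains to prove that each $\nu_s$ is exponentially weak Bernoulli. The
increments $H_k(\mu)-H_{k-1}(\mu)$ are at least $h$. So for $a\ge1$ and
$b>\ell$, Lemma \ref{lem-entropy} gives
\[
 I_\mu(x_{[-a,0)};x_{[\ell,b)}\mid x_{[0,\ell)})
 =(H_{a+\ell}-H_\ell)-(H_{a+b}-H_b)\le\delta_\ell .
\]
Let $a,b\to\infty$. The index $s$ is a function of $x_{[\ell,\infty)}$. By the
chain rule, conditioning also on $s$ cannot increase the left side. Each $s$
has probability $1/m$, so
\begin{equation}\label{eq-cmi}
 I_{\nu_s}(x_{(-\infty,0)};x_{[\ell,\infty)}\mid x_{[0,\ell)})\le m\delta_\ell .
\end{equation}
As $\sigma$ permutes the $\nu_s$, this holds for a window of length $\ell$ in
any position.

Let $g\ge2\ell$ and put
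\[
 X^-=x_{(-\infty,0)},\quad Y=x_{[0,\ell)},\quad Z=x_{[g-\ell,g)},\quad
 X^+=x_{[g,\infty)}.
\]
Compare their joint law under $\nu_s$ with
$\nu_s(X^-\mid Y)\,\nu_s(Y,Z)\,\nu_s(X^+\mid Z)$. The relative entropy is
\[
 I(X^-;Z\mid Y)+I(X^+;X^-,Y\mid Z)\le2m\delta_\ell,
\]
by \eqref{eq-cmi}. By Pinsker's inequality, the two laws are within
$2\sqrt{m\delta_\ell}$ in $L^1$. By item 1 of Proposition \ref{prop-phases},
summed over pairs of words, replacing $\nu_s(Y,Z)$ by $\nu_s(Y)\nu_s(Z)$ costs
at most $C_1^\ell\kappa^g$ for some constant $C_1$. After this replacement,
$X^-$ and $X^+$ are independent and have their original laws. Take
$\ell=\lfloor\eps g\rfloor$ with $\eps>0$ small. Both errors are then
exponentially small in $g$. This proves item 1 of Theorem \ref{theo-main}.

\subsection{Counting and zeta functions}

By \eqref{eq-expansion}, $L$ is meromorphic on $|z|<1/\theta$, and
\[
 1/\zeta_\F(z)=e^{G(z)}\prod_j(1-\lambda_jz)
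\]
with $G$ holomorphic on that disk. We may take $\rho$ and $\theta$ arbitrarily
close to $e^{\hcov}$. The quotient
\[
 \frac{\zeta_\F(z)}{\zeta_\Sigma(z)}
 =\exp\sum_{n\ge1}\frac{z^n}n\#(\PP_n\setminus\Sigma)
\]
is holomorphic on $|z|<e^{-\hper}$. With Proposition \ref{prop-cov}, this
proves item 2.

Item 3 follows from \eqref{eq-cyclic} and item 3 of Proposition
\ref{prop-phases}, since every locally constant function has a shift in $\D$.
If $\hper<h$, the points of $\PP_n\setminus\Sigma$ are absorbed in the error
term.

We have $\tr U^j=\sum_{p_i\mid j}p_i$ for all $j\ge1$. So the eigenvalues of
$U$ are the $p_i$th roots of unity, for $i=1,\dots,r$, and each has algebraic
multiplicity at most $r$. Item 4 follows from \eqref{eq-words} and
\eqref{eq-gap}. The polynomials are nonzero because $\#\LL_n\ge\lambda^n$. Item
5 is Proposition \ref{prop-approx}. This completes the proof of Theorem
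\ref{theo-main}.\qed

\subsection{The corollaries}

\begin{proof}[Proof of Corollary \ref{coro-power}]
By Lemma \ref{lem-power}, the list is sparse and $2fh/(f+h)\le2h/(\beta+1)$.
Apply Theorem \ref{theo-main}. The upper limit in the statement is $\sum p_i$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro-unique}]
We use two facts from \cite[Sections 1 and 2]{BR}, where the first is credited
to Miller, Ochem and Rosenfeld. If $b>1$ and
$\#\A\ge b+\sum_{w\in\F}b^{1-|w|}$, then $e^h\ge b$. If in addition
$c:=1-\sum_{w\in\F}(|w|-1)b^{-|w|}>0$, then $\#\LL_n\le e^{nh}/c$ for all $n$.

Here the first hypothesis holds strictly, hence also for a slightly larger $b$.
So $h>\log b\ge f$ and the list is sparse. As $c>2/3$, Theorem \ref{theo-main}
gives
\[
 \sum_ip_i=\limsup_ne^{-nh}\#\PP_n\le3/2 .
\]
Thus $r=p_1=1$, and items 1 and 4 of the theorem give the conclusions.

Condition \eqref{eq-pavlov} implies the hypothesis, since
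$1/b\le(3/\#\A)^{1/3}$. For a $\beta$-free shift with $\beta\ge12$, the list has
at most $(\#\A)^q$ words of least period $q$, each of length at least $12q$.
Since $\#\A\cdot b^{-12}\le2(2/3)^{12}<1/64$, we get
\[
 \sum_{w\in\F}|w|b^{-|w|}\le12\sum_{q\ge1}q\,64^{-q}<1/5 .\qedhere
\]
\end{proof}

\end{document}
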